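# More than half of the even Hecke–Maass forms have non-zero central $L$-value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at least 51.3% of the even Hecke–Maass cusp forms for $SL_2(\mathbb Z)$ have non-zero central $L$-value. The previous record was 50%, the Iwaniec–Sarnak barrier. The proof combines a new mollifier, the dispersion method, and the recent zero-free half-plane for Dirichlet $L$-functions. Independently of that half-plane, we improve the known proportion in intervals of length $T^\theta$ for every $0<\theta<1$.

## 1. Results

Let $u_j$ run over the Hecke–Maass cusp forms for $SL_2(\mathbb Z)$, with Laplace eigenvalue $\frac14+t_j^2$, Hecke eigenvalues $\lambda_j(n)$ and parity $\epsilon_j=\pm1$. The value $L(\frac12,u_j)$ is non-negative (Katok–Sarnak), and it vanishes if $u_j$ is odd. For $0<\theta\le1$ put
$$\kappa(\theta)=\liminf_{T\to\infty}\ \inf_{T^\theta\le G\le T}\frac{\#\{j:\ T<t_j\le T+G,\ L(\frac12,u_j)>0\}}{\#\{j:\ T<t_j\le T+G,\ \epsilon_j=1\}} .$$

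**Previous results.** Shenhui Liu [Li] proved that $\kappa(\theta)>0$. The best bounds I know of that do not assume GRH are due to Balkanova, Huang and Södergren [BHS]:
$$\kappa(\theta)\ge\frac{\Delta}{1+\Delta},\qquad \Delta=\min\Big(\frac{1+3\theta}4,\ 1-\alpha(\theta)\Big).\tag{1}$$
Here $\alpha(\theta)\ge0$ is explicit and vanishes for $\theta>2/3$. Liu and Qi [LQ] gave another proof, with harmonic weights.

In particular $\kappa(1)\ge\frac12$. This is the analogue of the theorem of Iwaniec and Sarnak [IS] for holomorphic forms. They showed that passing $\frac12$ is closely tied to excluding Landau–Siegel zeros.

**Theorem 1.** *For $0<\theta\le1$,*
$$\kappa(\theta)\ge\frac{\theta}{0.946+1.003\,\theta}.$$
*In particular $\kappa(\theta)>\frac12$ for $\theta\ge0.95$. For large $T$, at least $51.3\%$ of the even forms with $t_j\le T$ have $L(\frac12,u_j)>0$.*

**Theorem 2.** *We have $\kappa(\theta)\ge\Delta(\theta)/(1+\Delta(\theta))$, where*
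$$\Delta(\theta)=\begin{cases}(14+41\theta)/55,&0<\theta\le14/25,\\ 6\theta/5,&14/25\le\theta\le5/7,\\ (1+\theta)/2,&5/7\le\theta\le1.\end{cases}$$

Since $\Delta(\theta)>(1+3\theta)/4$ for $\theta<1$, the two theorems together improve (1) for every $\theta\in(0,1]$.

### Quoted results

Besides standard tools and the formulas of Kuznetsov and Motohashi recalled in §2, we use three results.

**(Q)** [OA, Theorem 1.1]. *No Dirichlet $L$-function, including $\zeta$, vanishes in $\Re s>7/8$.*

This is a 2026 preprint, refined in [BL]. We use it as a black box, and only for Theorem 1. By Littlewood's argument (as in [Ti, §14.2]) it gives $1/L(s,\chi)\ll(q(2+|\Im s|))^\varepsilon$ for $\Re s\ge\frac78+\varepsilon$ and every $\chi$ mod $q$. Perron's formula then gives
$$\sum_{n\le y}\mu(n)\chi(n)n^{i\tau}\ll y^{7/8}\big(yq(2+|\tau|)\big)^\varepsilon.\tag{2}$$

**(DI)** [DI, Theorem 12], as corrected in [BFI]. *Let $g_0$ be smooth and compactly supported in $(0,\infty)^2$. Then*
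$$\sum_{r\sim R,\ s\sim S,\ 0<|n|\le N}b_{n,r,s}\sum_{(rd,sc)=1}g_0\Big(\frac cC,\frac dD\Big)e\Big(n\frac{\overline{rd}}{sc}\Big)\ll(CDNRS)^\varepsilon\,\|b\|_2\,\mathcal J,$$
$$\mathcal J^2=CS(RS+N)(C+DR)+C^2DS\sqrt{(RS+N)R}+D^2NR .$$
*The constant depends only on $\varepsilon$, the support of $g_0$ and bounds for its derivatives.*

**(AD)** [M2]. *Uniformly for $1\le r\le x^{1/2}$,*
$$\sum_{n\le x}d(n)d(n+r)=xP_r(\log x)+O(x^{2/3+\varepsilon}),$$
*where $P_r$ is a quadratic polynomial with coefficients $O(r^\varepsilon)$.*

### Method

To pass $\frac12$ we use a mollifier longer than $T$. The off-diagonal terms of the second moment then contain sums like
$$\sum_{a,b,m}\mu(a)\mu(b)d(m)d(ab\pm m).$$
We design the mollifier so that each of its long terms has a prime factor of convenient size. The large moduli in $d(ab\pm m)$ are handled by dispersion in that prime. The small moduli are handled by (2) and the large sieve.

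Several ideas come from elsewhere.

- The dispersion argument follows Fouvry [Fo] and Bombieri–Friedlander–Iwaniec [BFI]. Small moduli are removed first, in the spirit of Drappeau [Dr].
- Mollifiers depending on prime factors go back to Feng [Fe]. Restricting a support in order to gain a factorization goes back to Motohashi–Pintz [MP].
- The diagonalization and the removal of harmonic weights are variants of those of Kowalski–Michel [KM].
- The continuous spectrum is discarded by positivity, as in [Li].

**Notation.** We write $n\sim N$ for $N<n\le2N$ in summation conditions. "Negligible" means $O_A(T^{-A})$ for all $A$. The small number $\varepsilon>0$ may change from line to line.

## 2. Twisted moments

From now on $0<\theta<1$ is fixed and $M\asymp T^\theta$. Put $\omega_j=2/L(1,\mathrm{sym}^2u_j)$, $d_{it}(n)=\sum_{ab=n}(a/b)^{it}$, and
$$h(t)=\frac{t^2+\frac14}{T^2}\Big(e^{-(t-T)^2/M^2}+e^{-(t+T)^2/M^2}\Big),\qquad g(u)=\int_{\mathbb R}t\tanh(\pi t)h(t)e^{itu}\,dt .$$
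Let $\Omega=g(0)/\pi^2\sim2\pi^{-3/2}TM$. Integration by parts gives
$$g(u)=\Re\big(e^{iTu}g_1(u)\big),\qquad g_1^{(k)}(u)\ll_{k,A}TM^{1+k}(1+M|u|)^{-A}.\tag{3}$$
Define
$$\mathcal V(y)=\frac1{2\pi i}\int_{(1)}y^{-z}e^{z^2}\frac{dz}z,$$
$$\mathcal T^+(m,n;h)=\sum_j\omega_j\lambda_j(m)\lambda_j(n)h(t_j)+\frac1\pi\int_{\mathbb R}\frac{d_{it}(m)d_{it}(n)}{|\zeta(1+2it)|^2}h(t)\,dt .$$
Define $\mathcal T^-$ in the same way, with $\epsilon_j\omega_j$ in place of $\omega_j$. For $m,n\le T^4$ the last integral is $O(T^\varepsilon M)$.

**Lemma 1.** *Let $m,n\le T^4$.*

*(a) $\mathcal T^+(m,n;h)=\Omega\,1_{m=n}+O(T^\varepsilon(mn)^{1/4})$. The error is negligible if $mn\le(TM)^{9/5}$.*

*(b) If $mn\le T^{9/5}$, then $\mathcal T^-(m,n;h)$ is negligible. The same holds for the test function $h(t)\mathcal V(y/(t^2+4))$, uniformly in $y>0$.*

*Proof.* Kuznetsov's formula [M1, Theorems 2.2, 2.4] expresses $\mathcal T^\pm$ as the diagonal term (for the sign $+$ only) plus
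$$\sum_c c^{-1}S(m,\pm n;c)\,\mathcal B^\pm(4\pi\sqrt{mn}/c).$$
The usual integral representations of the Bessel kernels give
$$\mathcal B^+(x)=\frac2{\pi^2}\int_{\mathbb R}\cos(x\cosh u)g(2u)\,du,\qquad \mathcal B^-(x)=\frac2{\pi^2}\int_{\mathbb R}\cos(x\sinh u)g(2u)\,du .$$
By (3) we may restrict to $|u|\le T^\varepsilon/M$. Repeated integration by parts shows that $\mathcal B^+$ is negligible for $x\le T^{1-2\varepsilon}M$, and that $\mathcal B^-$ is negligible for $x\le T^{1-\varepsilon}$. The second derivative test gives $\mathcal B^+(x)\ll TMx^{-1/2}$.

For $x\le1$, moving the defining Bessel integrals to $\Im t=-3/8$ gives $\mathcal B^\pm(x)\ll T^2x^{3/4}$. This controls the tail of the sum over $c$. Weil's bound now gives both claims. The second test function in (b) is holomorphic for $|\Im t|\le1$ and also satisfies (3). ∎

**Lemma 2.** *For $n\le(TM)^{3/5}$,*
$$\sum_j\omega_jh(t_j)L(\tfrac12,u_j)\lambda_j(n)=\Omega n^{-1/2}+O(MT^{1/3+\varepsilon}).$$

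*Proof.* Only $t_j\asymp T$ matter. By Cauchy's theorem,
$$L(\tfrac12,u_j)=\frac1{2\pi i}\int_{(\varepsilon)}\sum_\pm L(\tfrac12\pm z,u_j)(TM)^{\pm z}e^{z^2}\frac{dz}z .$$
For $|z|\le\log T$, the functional equation and Stirling's formula give
$$L(\tfrac12-z,u_j)=\epsilon_j\Big(\frac{t_j^2+4}{4\pi^2}\Big)^z\big(1+O(T^{-2+\varepsilon})\big)L(\tfrac12+z,u_j),$$
because the terms of order $1/t_j$ cancel between the gamma factors with $\pm it_j$. With the convexity bound, this yields
$$L(\tfrac12,u_j)=\sum_m\frac{\lambda_j(m)}{\sqrt m}\Big(\mathcal V\Big(\frac m{TM}\Big)+\epsilon_j\mathcal V\Big(\frac{4\pi^2mTM}{t_j^2+4}\Big)\Big)+O(T^{-1}).$$
The error is acceptable, since $\lambda_j(n)\ll n^{1/4}$.

The two sums may be truncated at $m\le T^{1+\varepsilon}M$ and $m\le T^{1+\varepsilon}/M$ respectively. Lemma 1 then gives $\Omega n^{-1/2}$ minus the continuous spectrum, up to a negligible error. In the continuous spectrum, the sums over $m$ are Mellin integrals of $\zeta(\frac12+z+it)\zeta(\frac12+z-it)$. By Weyl's bound they are $O(T^{1/3+\varepsilon})$. ∎

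For the second moment, let
$$\hat h(s)=\int_{\mathbb R}\frac{\Gamma(s+it)}{\Gamma(1-s+it)}\,t\,h(t)\,dt,$$
continued to an entire function by moving the contour down. For $0<\sigma<2$ put
$$\Phi^\pm(x)=\int_{(\sigma)}\phi^\pm(z)x^{-z}dz,\qquad \phi^-(z)=\frac{\Gamma(z)^2\,\hat h(\frac12-z)}{\sin\pi z},\qquad\phi^+(z)=\phi^-(z)\cos\pi z .$$
In Motohashi's notation, $\Phi^\pm(x)=x^{-1/2}\Psi^\pm(x;h)$. Let $\xi(x)=2\operatorname{arsinh}\sqrt x$.

**Lemma 3.**

*(a) $\Phi^+(x)\ll_A T^{-A}x^{-3/2}$ for $x\ge T^\varepsilon M^{-2}$. The same bound holds for $\Phi^-(x)$ when $x\ge T^{\varepsilon-2}$.*

*(b) $\int_{(\varepsilon)}|\phi^\pm(z)\,dz|\ll T^{1+2\varepsilon}M$, and the range $|\Im z|>2T$ is negligible.*

*(c) With $\xi=\xi(x)$,*
$$\Phi^+(x)=\int_{\mathbb R}t\tanh(\pi t)h(t)e^{it\xi}\mathcal A_t(\xi)\,dt,$$
*where $\xi^k\mathcal A_t^{(k)}(\xi)\ll_k(|t|\xi)^{-1/2}$ for $\xi\le1$.*

*Proof.* Let $z=\sigma+i\tau$, with $\sigma>0$ not an integer. Move the contour in $\hat h(\frac12-z)$ to $\Im t=-\sigma$. At the point $t-i\sigma$ the gamma quotient is
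$$\ll e^{\pi\min(|t|,|\tau|)}(1+|t+\tau|)^{-2\sigma}.$$
Hence
$$\int_{(\sigma)}|\phi^\pm(z)\,dz|\ll_\sigma T^{1\pm2\sigma}M,\tag{4}$$
and $|\tau|>2T$ contributes negligibly. This proves (b).

For an integer $k\ge1$, the integrand of $\hat h(\frac12-k)$ is odd in $t$. So $\hat h(\frac12-k)$ is a sum of residues at bounded points, and it is $O_k(e^{-T^2/M^2})$. Moving from $\sigma=3/2$ far to the right and using (4) proves (a) for $\Phi^-$.

Motohashi [M1, §3.3] gives the first of the following representations. The substitution $e^{\xi+v}=(x+y)/(y(1-y))$ gives the second:
$$\Phi^+(x)=2\pi\int_0^1\frac{g\big(\log\frac{x+y}{y(1-y)}\big)\,dy}{\sqrt{y(1-y)(x+y)}}=2\pi\int_0^\infty\frac{g(\xi+v)\,dv}{\sqrt{\sinh(v/2)\sinh(\xi+v/2)}} .$$
By (3) this is negligible for $x\ge T^\varepsilon M^{-2}$. Interpolating with (4) at $\sigma=7/4$ completes (a).

For (c), insert the definition of $g$. The function $(\sinh y)^{-1/2}$ is completely monotone. So the $k$-th $\xi$-derivative of the kernel is monotone in $v$ and is $O(v^{-1/2}\xi^{-1/2-k})$. Split the integral at $v=1/|t|$ and apply the second mean value theorem. ∎

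Put
$$\mathcal O(n)=\sum_\pm\sum_{1\le m<n}d(m)d(n\pm m)\Phi^\pm(m/n).$$
Motohashi's exact formula ([M1, Lemma 3.8], restated in [Li] and [BHS]) gives, for $n\le T^3$,
$$\begin{aligned}\sum_j\omega_jh(t_j)L(\tfrac12,u_j)^2\lambda_j(n)={}&\frac{d(n)}{\sqrt n}(\Omega_1-\Omega_2\log n)+\frac{\mathcal O(n)}{\pi^3\sqrt n}\\&-\frac1\pi\int_{\mathbb R}\frac{|\zeta(\frac12+it)|^4}{|\zeta(1+2it)|^2}d_{it}(n)h(t)\,dt+O(T^{-A}).\end{aligned}\tag{5}$$
Here $\Omega_1\sim2\Omega\log T$ and $\Omega_2\sim\Omega$ are independent of $n$ (see [Li, §4.1]). The omitted terms involve $\Phi^\pm(x)$ with $x\ge1$, or $h'(-i/2)$. They are negligible by Lemma 3(a) and the definition of $h$.

## 3. Reduction to an off-diagonal estimate

Fix a large integer $p_0$. Let $P=\prod_{p\le p_0}p$ and $\rho=\varphi(P)/P$, and let $\sum'$ denote summation over $(r,P)=1$. Let $Y:\mathbb N\to[0,100]$ be supported on $r\le(TM)^{0.55}$. Put
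$$y_r=\mu(r)Y(r)1_{(r,P)=1},\qquad x_n=\sum_s\frac{\mu(s)d(s)}s\,y_{ns}\ll\log^2T .\tag{6}$$

**Proposition 4.** *Let $c,I_1,I_2,I_3>0$ be constants. Suppose that, uniformly for $M\asymp T^\theta$, there are such a function $Y$ and a number $\mathcal L\sim c\log T$ with the following properties for every fixed $p_0$ and $n_0$:*
$${\sum_r}'\frac{Y(r)}r\sim I_1\rho\mathcal L,\qquad{\sum_r}'\frac{Y(r)^2}r\le(I_2+o(1))\rho\mathcal L,$$
$$2{\sum_r}'\sum_p\frac{\log p}{rp}Y(r)Y(rp)\le(I_3+o(1))\rho\mathcal L^2,$$
$$\sum_s\frac1s\sum_{a,b}\frac{x_{sa}x_{sb}}{ab}\,\mathcal O(n_0ab)\ll TM.\tag{7}$$
*Then $\kappa(\theta')\ge\kappa_0:=I_1^2/(I_2/c+I_3)$ for all $\theta<\theta'\le1$.*

*Proof.* **Step 1: the harmonic weights.** Let $w_j=\sum_{n\mid P^J}\lambda_j(n^2)/n$. Uniformly for $|\lambda(p)|\le p^{1/4}+p^{-1/4}$, the series $\sum_k\lambda(p^{2k})p^{-k}$ converges to
$$\frac{1+1/p}{(1+1/p)^2-\lambda(p)^2/p}>0 .$$
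So we can fix $J\ge p_0$ such that all $w_j>0$, and such that the same holds with $d_{it}$ in place of $\lambda_j$.

Let $\mathcal R_j=L(1,\mathrm{sym}^2u_j)/\zeta(2)$, so that $\omega_j\mathcal R_j=12/\pi^2$. The symmetric square has conductor $\asymp t_j^2$. A contour shift and the convexity bound therefore give
$$\mathcal R_j=\sum_n\frac{\lambda_j(n^2)}ne^{-n/X}+O(t_j^{1/2+\varepsilon}X^{-1/2}).$$
Take $X=TM^{1/2}$. Lemma 1(a) gives
$$\sum_j\omega_jh(t_j)|\mathcal R_j-w_j|^2\ll\Omega\sum_{n>p_0}n^{-2}+o(\Omega)+T^\varepsilon(M+X)\ll\Omega/p_0 .$$
Thus for large $T$ and any set $\mathcal S$ of forms, with an absolute implied constant,
$$\frac{12}{\pi^2}\sum_{j\in\mathcal S}h(t_j)=\sum_{j\in\mathcal S}\omega_jw_jh(t_j)+O(\Omega p_0^{-1/2}).\tag{8}$$
By Lemma 1, $\sum_{\epsilon_j=1}\omega_jw_jh(t_j)\sim\Omega/2$. Since $p_0$ is arbitrary, it follows that $\sum_{\epsilon_j=1}h(t_j)\sim\pi^2\Omega/24$.

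**Step 2: the first moment.** Put
$$E_j=\prod_{p\le p_0}\Big(1-\frac{\lambda_j(p)}{\sqrt p}+\frac1p\Big),\qquad\mathcal M_j=E_j\sum_n\frac{x_n\lambda_j(n)}{\sqrt n}.$$
For $k=1,2$, the Hecke relations give a fixed finite expansion
$$w_jE_j^k=\sum_{n_0\mid P^\infty}c_k(n_0)\lambda_j(n_0)n_0^{-1/2}.$$
As polynomials in the $\lambda(p)$, the $\lambda(n_0)$ are orthonormal for the product Sato–Tate measure, and $w$ has mean $1$. Moreover
$$\sum_{n_0\mid P^\infty}\frac{\lambda(n_0)}{\sqrt{n_0}}=E^{-1},\qquad\sum_{n_0\mid P^\infty}\frac{d(n_0)\lambda(n_0)}{\sqrt{n_0}}=\rho E^{-2}.$$
Taking inner products gives $\sum c_1(n_0)/n_0=1$ and $\sum c_2(n_0)d(n_0)/n_0=\rho$.

From (6) we obtain $y_r=\sum_nx_{rn}d(n)/n$ and $\sum_nx_n/n=\sum_r\mu(r)y_r/r$. Apply Lemma 2, whose error contributes $O(MT^{14/15})$. The non-squarefree $r$ contribute $O(\rho\mathcal L/p_0)$ to $\sum'Y(r)/r$. Hence
$$\sum_j\omega_jw_jh(t_j)L(\tfrac12,u_j)\mathcal M_j=\big(I_1+O(1/p_0)\big)\rho\,\Omega\mathcal L .\tag{9}$$

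**Step 3: the second moment.** By the Hecke relations,
$$\Big(\sum_n\frac{x_n\lambda_j(n)}{\sqrt n}\Big)^2=\sum_s\frac1s\sum_{a,b}\frac{x_{sa}x_{sb}}{\sqrt{ab}}\lambda_j(ab).$$
Insert (5). The continuous spectrum contributes at most $0$, because $d_{it}$ is real, satisfies the Hecke relations, and makes $w$ positive. The terms $\mathcal O(n)$ are covered by (7). The main term is
$$\rho\big(\Omega_1\mathcal Q(0)+\Omega_2\mathcal Q'(0)\big)+O(\Omega\mathcal Q(0)),$$
where
$$\mathcal Q(z)=\sum_s\frac1s\sum_{a,b}\frac{x_{sa}x_{sb}d(ab)}{(ab)^{1+z}}=\sum_r\prod_{p\mid r}\Big(\frac1p-\frac1{p^{2+2z}}\Big)\Big(\sum_n\frac{x_{rn}d(n)}{n^{1+z}}\Big)^2 .$$
To check this identity, compare the coefficients of $x_{n_1}x_{n_2}$. On both sides, a prime dividing exactly one of $n_1,n_2$ gives the factor $2p^{-1-z}$, and a prime dividing both gives $p^{-1}+3p^{-2-2z}$.

At $z=0$ the inner sum equals $y_r$, and its derivative is $-2\sum_py_{rp}(\log p)/p$. The product over $p\mid r$ has logarithmic derivative $O(\log\log T)$. Hence
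$$0\le\mathcal Q(0)\le{\sum_r}'\frac{Y(r)^2}r,\qquad\mathcal Q'(0)\le4{\sum_r}'\sum_p\frac{\log p}{rp}Y(r)Y(rp)+o(\mathcal L^2).$$
Therefore
$$\sum_j\omega_jw_jh(t_j)L(\tfrac12,u_j)^2\mathcal M_j^2\le2\big(I_2/c+I_3+o(1)\big)\rho^2\Omega\mathcal L^2.\tag{10}$$

**Step 4: conclusion.** Apply Cauchy–Schwarz to (9) and (10), use (8), and let $p_0\to\infty$ after $T\to\infty$. This gives
$$\sum_{L(1/2,u_j)\ne0}h(t_j)\ge(\kappa_0-o(1))\sum_{\epsilon_j=1}h(t_j).$$
Let $T^{\theta'}\le G\le T$. Keep $M=T^\theta$ fixed, integrate the centre of $h$ over $[T,T+G]$, and divide by $\sqrt\pi M$. Away from the endpoints, the resulting weight is $1+o(1)$ inside the interval and negligible outside. The $O(TM\log T)=o(TG)$ forms within $M\log T$ of an endpoint have weight $O(1)$. The proposition follows. ∎

## 4. Proof of Theorem 2

Fix a small $\eta>0$. Let $L=T^{\Delta(\theta)-\eta}$, $Y(r)=1_{r\le L}$ and $\mathcal L=\log L$. Then $I_1=I_2=I_3=1$ and $c=\Delta(\theta)-\eta$. By Proposition 4 and the continuity of $\Delta$, it suffices to prove
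$$\sum_{n\ll L^2}\frac{c(n)}n\mathcal O(n)\ll TM$$
for arbitrary coefficients $c(n)\ll T^\varepsilon$.

Since $L^2\le T^{2-2\eta}$, the terms with $\Phi^-$ are negligible. For $\Phi^+$, split into ranges $n\sim N$ and $m\sim H$. By Lemma 3(a) we may assume $H\le T^\varepsilon N/M^2$. Put $V=T\sqrt{H/N}\ge1$. By Lemma 3(c), it suffices to show that $S/(NV^{1/2})$ is bounded by a negative power of $T$, where
$$S=\sum_{n\sim N}\sum_{m\sim H}c(n)d(m)d(n+m)\,w(m/n)\,e^{it\xi(m/n)},\qquad|t|\asymp T,\quad x^kw^{(k)}(x)\ll_k1 .$$

**The case $\theta\ge14/25$.** Here $N\ll T^{-2\eta}\min(TM,M^{12/5})$. Hence $H/V\ll T^{-\eta}$ and $H^2N^{-1/3}\ll T^{-\eta}$.

Apply Cauchy–Schwarz in $n$, insert a smooth majorant, and expand the square. For $m_1\ne m_2$, evaluate the sum over $n$ by (AD) and partial summation. The phase $t\xi(m_1/n)-t\xi(m_2/n)$ has $k$-th derivative of size $V|m_1-m_2|H^{-1}N^{-k}$. Since $V/H\gg T^\eta$, integration by parts shows that the main term of (AD) is negligible. The error term contributes $O(VN^{2/3+\varepsilon})$.

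Adding the terms $m_1=m_2$, we get
$$|S|^2\ll T^\varepsilon(N^2H+N^{5/3}H^2V)\ll N^2VT^{\varepsilon-\eta}.$$

**The case $\theta\le14/25$.** Write $m=ky$. By symmetry we may assume $k\le y$, so $k\ll H^{1/2}$. Fix $k$, put $X=H/k$, and call the corresponding sum $S_k$. In it, $y$ runs over a subinterval of $(X,2X]$.

Let $1\le B\le X$. Partition the integers $\ell=n+ky$ into fixed blocks of length $kB$. Each $n$ meets $O(X/B)$ blocks. Apply Cauchy–Schwarz in $n$ and the block, and write the two copies of $\ell$ as $\ell$ and $\ell+kr$. Removing $w$ by partial summation gives
$$|S_k|^2\ll T^\varepsilon\frac{NX}B\sum_{\ell\asymp N}\sum_{|r|\le B}\max_I\Big|\sum_{y\in I}e^{if(y)}\Big|.$$
Here $I$ runs over intervals on which $y\sim X$ and $y+r\sim X$, and
$$f(y)=t\xi\Big(\frac{k(y+r)}{\ell-ky}\Big)-t\xi\Big(\frac{ky}{\ell-ky}\Big)=t\int_0^r\Big(\frac k{(y+v)(\ell+kv)}\Big)^{1/2}dv .$$
Thus $|f^{(4)}|\asymp V|r|X^{-5}$. The fourth derivative test [Ti, Theorem 5.13] gives
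$$|S_k|^2\ll T^\varepsilon N^2X^2\Big(B^{-1}+(VB/X^5)^{1/14}+X^{-1/4}(VB/X^5)^{-1/14}\Big).$$
Take $B=(X^5/V)^{1/15}$. Then
$$S_k\ll T^\varepsilon N\big(X^{5/6}V^{1/30}+X^{25/24}V^{-1/30}\big),$$
and this bound is trivially true if $B<1$. Summing over $k$,
$$\frac{|S|}{NV^{1/2}}\ll T^\varepsilon\Big((HV^{-28/55})^{11/12}+(HV^{-64/125})^{25/24}\Big).$$
Finally, $64/125>28/55$ and
$$HV^{-28/55}\ll T^\varepsilon NT^{-28/55}M^{-82/55}\ll T^{-\eta}.$$
This proves Theorem 2. ∎

## 5. A dispersion estimate

Let $W$ be smooth and supported in $[\frac12,2]$, with $W^{(k)}\ll_k1$. For $Q,R\ge1$ put
$$D(n)=\sum_{q\mid n}W(q/Q)=\sum_r\vartheta_rc_r(n),\qquad\vartheta_r=\sum_{q\equiv0\ (r)}\frac{W(q/Q)}q\ll\frac1r .$$
Here $c_r$ is the Ramanujan sum, and $\vartheta_r=0$ for $r>2Q$. Let $D^\sharp$ be the part with $r\le R$, and let $F=D-D^\sharp$. Since $c_r(n)=\sum_{e\mid(r,n)}e\mu(r/e)$,
$$D^\sharp(n)=\sum_{e\mid n,\ e\le R}\psi_e,\qquad\psi_e\ll\log2R.\tag{11}$$
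In particular $F(n)\ll d(n)\log2R$.

**Proposition 5.** *Let $N=KX$, $1\le H\le K$, $K^3H^5\le N$ and $Q\ll N^{1/2}$. Suppose $QR\le XN^{-\eta'}$ for a fixed $\eta'>0$. Let $|\beta_k|,|\gamma_m|\le1$, with $\beta$ supported on primes $k\sim K$ and $\gamma$ supported on $[1,H]$ or on $[-H,-1]$. Then*
$$\sum_{\ell\asymp X}\Big|\sum_{k,m}\beta_k\gamma_mF(k\ell+m)\Big|^2\ll N^{1+\varepsilon}K\Big(\frac HK+\frac{H^2}R+\Big(\frac{K^3H^5}N\Big)^{1/4}\Big).$$

*Proof.* Insert a smooth majorant and expand the square in $k$. The terms $k_1=k_2$ contribute
$$\ll N^\varepsilon\sum_{n\asymp N}\Big|\sum_m\gamma_mF(n+m)\Big|^2 .$$
Smooth and expand this sum too. Its terms $m_1=m_2$ give $O(N^{1+\varepsilon}H)$.

It remains to bound two sums of the form
$$\sum_{k_1,k_2,m_1,m_2}a(k_1,k_2,m_1,m_2)\sum_\ell f(\ell/X_*)F(k_1\ell+m_1)\overline{F(k_2\ell+m_2)},\tag{12}$$
with $|a|\le1$, $f\in C_c^\infty(0,\infty)$ and $X_*=N/K_*$. The two cases are:

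- **(A)** $K_*=K$, and $k_1,k_2\sim K$ are distinct primes. Put $\varrho=1$.
- **(B)** $K_*=k_1=k_2=1$, and $m_1\ne m_2$. Put $\varrho=H$.

Let $\Xi=k_2m_1-k_1m_2$. Since $H\le K$, in both cases
$$0<|\Xi|\ll K_*H,\qquad(k_1,k_2)=(k_i,m_i)=(\Xi,k_1k_2)=1 .$$
For given $k_1,k_2$, each value of $\Xi$ occurs at most $\varrho$ times. The product of the two values of $F$ in (12) is periodic in $\ell$, and we apply Poisson summation.

**The zero frequency.** For a prime $k\nmid m$ we have $c_{k^j}(k\ell+m)=\mu(k^j)$. Hence
$$F(k\ell+m)=\sum_{(r,k)=1}\vartheta_{r,k}\,c_r(k\ell+m),\qquad\vartheta_{r,k}=\vartheta_r1_{r>R}-\vartheta_{kr}1_{kr>R}\ll\frac1{\max(r,R)} .$$
The same holds for $k=1$, with $\vartheta_{r,1}=\vartheta_r1_{r>R}$. By orthogonality, the mean of the product over a period is
$$\sum_{(r,k_1k_2)=1}\vartheta_{r,k_1}\overline{\vartheta_{r,k_2}}\,c_r(\Xi)\ll\sum_r\frac{(r,\Xi)}{\max(r,R)^2}\ll\frac{N^\varepsilon}R .$$
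So the zero frequency contributes $O(N^{1+\varepsilon}K_*H^2/R)$ to (12).

**The non-zero frequencies.** Write $F=D-D^\sharp$. Every product involving $D^\sharp$ is a combination of functions of period at most $2QR\le2X_*N^{-\eta'}$. Its non-zero frequencies therefore contribute $O(N^{-A})$.

This leaves $D\overline D$, that is, the congruences $q_i\mid k_i\ell+m_i$ for $i=1,2$. Write $q_1=gc$ and $q_2=gd$ with $(c,d)=1$, and put $v=g\cdot cd$. The congruences are soluble exactly when
$$g\mid\Xi\qquad\text{and}\qquad(k_1d,k_2c)=1 .$$
They then define one class $\ell_0$ mod $v$.

Write $k_1\ell_0+m_1=gcx$ and $k_2\ell_0+m_2=gdy$. Then $k_2cx-k_1dy=\Xi/g$, so
$$\frac{\ell_0}v=\frac y{k_2c}-\frac{m_2}{k_2v}\equiv-\frac\Xi g\,\frac{\overline{k_1d}}{k_2c}-\frac{m_2}{k_2v}\pmod1 .$$
The non-zero frequencies of $\sum_{\ell\equiv\ell_0\,(v)}f(\ell/X_*)$ are
$$\sum_{j\ne0}e(j\ell_0/v)\int_{\mathbb R}f(uv/X_*)e(-ju)\,du .$$
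Here $u\asymp gX_*/Q^2$, and we may truncate at $|j|\le N^\varepsilon Q^2/(gX_*)\ll N^\varepsilon K_*$. Then $e(-jm_2/(k_2v))=1+O(N^{\varepsilon-1}H)$. Replacing this factor by $1$ costs $O(N^\varepsilon K_*^2H^3)$ in total, which is $O(N^{1+\varepsilon}H)$.

Fix $g$ and $u$. The weight
$$W(gc/Q)\overline{W(gd/Q)}f(uv/X_*)$$
is a function of $(gc/Q,gd/Q)$ with bounded derivatives. Apply (DI) with $r=k_1$, $s=k_2$, $C=D=Q/g$, and $n=-j\Xi/g\ll N^\varepsilon K_*^2H$. This gives
$$\mathcal J\ll N^\varepsilon\frac Qg\big(K_*^2H^{1/2}+Q^{1/2}K_*^{5/4}H^{1/4}\big).$$

Let $\mathcal N_g$ count the quadruples $(k_1,k_2,m_1,m_2)$ with $g\mid\Xi$. Each coefficient $b_{n,k_1,k_2}$ is a sum of $O(N^\varepsilon\varrho)$ bounded terms. Hence
$$\|b\|_2^2\ll N^\varepsilon\varrho\,\mathcal N_g\,Q^2/(gX_*).$$
The divisor bound gives $\sum_g\mathcal N_g\ll N^\varepsilon K_*^2H^2$. By Cauchy–Schwarz, $\sum_g(\mathcal N_g/g)^{1/2}\ll N^\varepsilon K_*H$.

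Integrating over $u$ and summing over $g$, we obtain
$$N^\varepsilon\sum_g\frac{gX_*}{Q^2}\|b\|_2\,\mathcal J\ll N^\varepsilon\varrho^{1/2}\big(N^{1/2}K_*^{5/2}H^{3/2}+N^{3/4}K_*^{7/4}H^{5/4}\big).$$
Since $H\le K$, this bound is larger in case (A) than in case (B). In case (A) it equals
$$N^{1+\varepsilon}K\big((K^3H^3/N)^{1/2}+(K^3H^5/N)^{1/4}\big).$$
The second term dominates because $K^3H^5\le N$. ∎

## 6. The off-diagonal terms for a long mollifier

Fix a small $\eta>0$ and put $Z=M^{1-\eta}$. For a set $\mathcal K$ of primes, let $\nu_{\mathcal K}(a)$ count the primes in $\mathcal K$ dividing $a$. Call a sequence *basic* if it has one of the following forms, with $s\le T^3$.

- **Type I:** $\alpha_a=\mu(a)1_{(a,s)=1}1_{a\le U}$, where $U\le Z$.
- **Type II:** $\alpha_a=\mu(a)1_{(a,s)=1}1_{a\le U}\,\nu_{\mathcal K}(a)$, where $\mathcal K\subset(K,2K]$, $K\ge1$, and
$$U\le Z^{11/10},\qquad U^2\le KZ^2,\qquad K^3U^8\le Z^{10},\qquad KU^7\le Z^8.\tag{13}$$

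For every basic sequence,
$$\sum_{a\le y}\alpha_{ea}\chi(a)a^{i\tau}\ll T^\varepsilon Ze^{-7/8},\tag{14}$$
provided that $|\tau|$ and the modulus of $\chi$ are $T^{O(1)}$. For type I this is (2), with the coprimality conditions absorbed into $\chi$. For type II, use $\nu_{\mathcal K}(ea)=\nu_{\mathcal K}(e)+\nu_{\mathcal K}(a)$, and in the second term write $a=ka'$ with $k\in\mathcal K$. Then (2) gives the bound $T^\varepsilon K^{1/8}(U/e)^{7/8}$, and the last condition in (13) applies.

**Proposition 6.** *For basic $\alpha,\beta$ and fixed $n_0$,*
$$\sum_{a,b}\frac{\alpha_a\beta_b}{ab}\,\mathcal O(n_0ab)\ll TM^{1-\eta/3}.$$

*Proof.* **Step 1: parameters.** Restrict to $a\sim A$ and $b\sim B$. By symmetry assume $B\le A$. Put
$$N=AB,\qquad H=\frac{4n_0N}{MZ},\qquad R=H^2M^\eta .$$
By Lemma 3(a), the terms with $m>H$ are negligible. So we may assume $H\ge1$. This forces $A>Z$, so $\alpha$ has type II. From $N\le U^2$ and (13),
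$$\frac HK\ll M^{-\eta},\qquad\frac{K^3H^5}N\ll M^{-5\eta},\qquad R^2\ll\frac{A^4B^4}{Z^8}\le B,\qquad\frac{K^2R^2}N\ll M^{-3\eta}.\tag{15}$$

**Step 2: separation of variables.** Separate $m$ from $ab$ in $\Phi^\pm$ by Lemma 3(b). Next write
$$d(n)=2\sum_{q\mid n}\psi(q/\sqrt n),$$
where $\psi$ is smooth, $\psi(x)+\psi(1/x)=1$, and $\psi(x)=0$ for $x\ge2$. For $n=n_0ab\pm m$, replacing $\sqrt n$ by $\sqrt{n_0ab}$ changes $d(n)$ by $O(T^\varepsilon H/N)$. The total effect is $O(T^{1+\varepsilon}MH^2/N)$, which is acceptable by (15).

Insert a smooth dyadic partition in $q$, and separate $q$ from $ab$ by Mellin inversion. It now suffices to prove, for $Q\ll N^{1/2}$, that
$$\sum_{a,b}\sum_{1\le m\le H}\alpha'_a\beta'_b\gamma_mD(n_0ab\pm m)\ll T^\varepsilon NM^{-\eta/2}.\tag{16}$$
Here $|\gamma_m|\le1$, $\alpha'_a=\alpha_a(a/A)^z1_{a\sim A}$ and $\beta'_b=\beta_b(b/B)^z1_{b\sim B}$, with $|\Re z|\le1$ and $|\Im z|\le T^2$. We split $D=F+D^\sharp$.

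**Step 3: the part $F$.** Open $\nu_{\mathcal K}(a)$ by writing $a=ka'$ with $k\in\mathcal K$ and $a'\asymp A/K$. Then $\mu(a)=-\mu(a')1_{k\nmid a'}$. Dropping the condition $k\nmid a'$ costs $O(T^\varepsilon NH/K)$. Perron's formula removes the condition $A<ka'\le\min(2A,U)$, at the cost of a logarithm.

Now put $\ell=n_0a'b\asymp X:=N/K$ and apply Cauchy–Schwarz in $\ell$. By (15), Proposition 5 applies. It bounds the square of the sum by
$$T^\varepsilon X\cdot NKM^{-\eta}=T^\varepsilon N^2M^{-\eta},$$
as required.

**Step 4: the part $D^\sharp$.** By (11), we must sum over $e\le R$ with the condition $e\mid n_0ab\pm m$. Put
$$e_0=(e,n_0),\qquad e_1=(e/e_0,a),\qquad e_2=(e/(e_0e_1),b),\qquad f=e/(e_0e_1e_2).$$
Then $e_0e_1e_2\mid m$. Dividing the congruence by $e_0e_1e_2$ gives a congruence between units modulo $f$. Detect it by characters mod $f$, and pass to the primitive characters mod $r$ that induce them, writing $f=rg$. The contribution to (16) is
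$$\ll T^\varepsilon\sum_{e_0\mid n_0}\ \sum_{e_1,e_2,g\le R}\frac1g\sum_{r\le R}\frac1r\sum_{\chi\bmod r}^{*}|\mathsf A(\chi)\mathsf B(\chi)\mathsf C(\bar\chi)|,$$
where
$$\mathsf A(\chi)=\sum_{(a,e_2g)=1}\alpha'_{e_1a}\chi(a),\qquad\mathsf B(\chi)=\sum_{(b,g)=1}\beta'_{e_2b}\chi(b),\qquad\mathsf C(\chi)=\sum_{(m,g)=1}\gamma_{e_0e_1e_2m}\chi(m).$$

By (14) and partial summation, $\mathsf A\ll T^\varepsilon Ze_1^{-1/2}$ and $\mathsf B\ll T^\varepsilon Ze_2^{-1/2}$. Restrict to $r\sim R_1\le R$, and recall that $R^2\ll B$. The multiplicative large sieve and the pointwise bound for $\mathsf B$ give
$$\sum_{r,\chi}|\mathsf C|^2\ll\frac{(H+R_1^2)H}{e_1e_2},\qquad\sum_{r,\chi}|\mathsf B|^2\ll T^\varepsilon\frac{\min(R_1Z,B)^2}{e_2}.$$
By Cauchy–Schwarz, the range $r\sim R_1$ contributes
$$\ll\frac{T^\varepsilon Z}{e_1e_2R_1}(H+R_1H^{1/2})\min(R_1Z,B)\le\frac{T^\varepsilon}{e_1e_2}\big(HZ^2+H^{1/2}ZB\big).$$
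We have $HZ^2\ll NM^{-\eta}$. Since $B\le N^{1/2}$, we also have $H^{1/2}ZB\ll NM^{-\eta/2}$. The remaining sums cost only logarithms. This proves (16). ∎

## 7. Proof of Theorem 1

Let $\delta_i=i/100$. For $1\le i\le10$ put
$$v_i=\min\Big(\frac{2-8\delta_i}3,\ 1-7\delta_i\Big),\qquad\Lambda_i=\log\frac{v_i}{2\delta_i},\qquad\mathcal I_i=(Z^{1+\delta_{i-1}},Z^{1+\delta_i}].$$
Let $\mathcal P_i$ be the set of primes in $(Z^{2\delta_i},Z^{v_i}]$, and write $\nu_i=\nu_{\mathcal P_i}$. The sets $\mathcal P_i$ decrease with $i$, and $\sum_{p\in\mathcal P_i}1/p\to\Lambda_i$. Define
$$Y(r)=1_{r\le Z}+\sum_{i=1}^{10}\frac{\nu_i(r)}{1+\Lambda_i}\,1_{r\in\mathcal I_i}.$$
Then $0\le Y\le55$, and $Y$ is supported on $r\le Z^{1.1}\le(TM)^{0.55}$.

### The off-diagonal condition

Write $1_{\mathcal I_i}$ as a difference of two initial segments. Split $\mathcal P_i$ into dyadic sets $\mathcal K\subset(K,2K]$ with $Z^{2\delta_i}\le K\le Z^{v_i}$.

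Fix $s$. On the support of $y_{sa}$ we have $\nu_{\mathcal K}(sa)=\nu_{\mathcal K}(s)+\nu_{\mathcal K}(a)$.

- The first term vanishes unless $s>K$. In that case $a\le Z^{1+\delta_i}/K\le Z$, so it gives a sequence of type I.
- The second term gives a sequence of type II with $U\le Z^{1+\delta_i}$. The conditions (13) hold by the choice of $\mathcal P_i$.

So $a\mapsto y_{sa}$ is a combination of $O(\log T)$ basic sequences with bounded coefficients. Now (6) and Proposition 6 give (7).

### The main terms

Take $\mathcal L=\log Z$, so that $c=(1-\eta)\theta$. Put
$$\sigma=\frac1{100}\sum_{i=1}^{10}\frac{\Lambda_i}{1+\Lambda_i}.$$
For $(e,P)=1$,
$${\sum_{r\in\mathcal I_i,\ e\mid r}}'\ \frac1r\le\frac1e\Big(\frac{\rho\mathcal L}{100}+O(1)\Big),$$
with equality when $e\le Z$. Hence, for $j\ge i$,
$${\sum_{r\in\mathcal I_i}}'\frac{\nu_i(r)}r\sim\frac{\rho\mathcal L}{100}\Lambda_i,\qquad{\sum_{r\in\mathcal I_i}}'\frac{\nu_i(r)\nu_j(r)}r\le\frac{\rho\mathcal L}{100}\big(\Lambda_j+\Lambda_i\Lambda_j+o(1)\big).\tag{17}$$
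So we may take $I_1=I_2=1+\sigma$.

For $I_3$, we bound
$$\frac1{\rho\mathcal L^2}{\sum_r}'\sum_p\frac{\log p}{rp}Y(r)Y(rp)$$
in three ranges, using Mertens' theorem and omitting terms $o(1)$.

1. The range $rp\le Z$ gives $\frac12$.

2. Suppose $r\le Z$ and $rp\in\mathcal I_j$. Use $\nu_j(rp)\le\nu_j(r)+1_{p\in\mathcal P_j}$. Sum first over $p$ in the first term, and first over $r$ in the second. The contribution is at most
$$\frac1{100(1+\Lambda_j)\mathcal L}\sum_{q\in\mathcal P_j}\frac{\log(Z/q)+\log q}q=\frac{\Lambda_j}{100(1+\Lambda_j)} .$$
Summing over $j$ gives $\sigma$.

3. Suppose $r\in\mathcal I_i$ and $rp\in\mathcal I_j$, with $i\le j$. Then $p<Z^{\delta_j}$, so $\nu_j(rp)=\nu_j(r)$. For $i<j$, (17) bounds the contribution by
$$10^{-4}\,\frac{\Lambda_j+\Lambda_i\Lambda_j}{(1+\Lambda_i)(1+\Lambda_j)} .$$
For $i=j$, the sum over $p$ is $\log(Z^{1+\delta_i}/r)+O(1)$, and we get half of this bound.

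Since $\min(\Lambda_i,\Lambda_j)\le\sqrt{\Lambda_i\Lambda_j}\le\frac14(1+\Lambda_i)(1+\Lambda_j)$, we may take
$$I_3=1+2\sigma+\sigma^2+\frac1{400}.$$
Therefore
$$\frac1{\kappa_0}=\frac{I_2/c+I_3}{I_1^2}\le\frac1{(1-\eta)\theta(1+\sigma)}+1+\frac1{400}.\tag{18}$$

### The constant

| $i$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|
| $e^{\Lambda_i}$ | 32 | 46/3 | 88/9 | 7 | 16/3 | 38/9 | 24/7 | 11/4 | 37/18 | 3/2 |
| $\Lambda_i/(1+\Lambda_i)\ge$ | .77 | .73 | .69 | .66 | .62 | .59 | .55 | .50 | .41 | .28 |

The last row sums to $5.80$. So $\sigma\ge0.058$ and $1/(1+\sigma)<0.946$.

For small $\eta$, Proposition 4 and (18) give
$$\kappa(\theta')\ge\frac\theta{0.946+1.003\,\theta}\qquad(0<\theta<\theta'\le1).$$
Letting $\theta\to\theta'$ proves the stated bound. In particular $\kappa(1)\ge1/1.949>0.513$, and summing over dyadic intervals gives the statement for $t_j\le T$. ∎
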